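# Geometric convergence of the balanced inverse iteration and generic discreteness of the planar p‑Laplace spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bobkov and Galimov introduced an inverse iteration for higher eigenvalues of the Dirichlet $p$-Laplacian. They proved subsequential convergence and asked whether the whole sequence converges. We prove that it does, at a geometric rate and for every admissible initial guess, in two settings: on every domain of finite measure when $p=2$, and on almost every smooth planar domain for each $p>3/2$. We also show that on almost every such planar domain all eigenfunctions are nondegenerate and the spectrum is discrete.

## 1. Introduction

Let $1<p<\infty$ and let $\Omega\subset\mathbb R^N$ be a domain of finite measure. Write $j(\xi)=|\xi|^{p-2}\xi$ for scalars and vectors, and $R[u]=\|\nabla u\|_p^p/\|u\|_p^p$. An eigenfunction is a nonzero solution $u\in W_0^{1,p}(\Omega)$ of $-\Delta_pu=\lambda j(u)$. *Normalized* means $\|u\|_p=1$.

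The algorithm of [BG] is as follows. Fix a continuous, strictly decreasing $\beta:[0,1]\to[0,1]$ with $\beta(0)=1$ and $\beta(1)=0$, and let $\alpha^*$ be its fixed point. Choose a sign-changing $u_0\in L^\infty(\Omega)$ whose zero set is null. Given $u_k$, put $v_k=u_k/\|u_k\|_p$ and solve
$$-\Delta_pu_{k+1}=\alpha_k(v_k^+)^{p-1}-\beta(\alpha_k)(v_k^-)^{p-1},\qquad u_{k+1}\in W_0^{1,p}(\Omega).$$
Here $\alpha_k\in(0,1)$ is any number for which $R[u_{k+1}^+]=R[u_{k+1}^-]$. We call such a sequence a *run*, and write $R_k=R[u_k]$ for $k\ge1$.

### Known results

**Theorem** ([BG, Theorems 3.1, 3.2]). *Runs exist. In every run, $\alpha_k\to\alpha^*$ and $R_k$ decreases to an eigenvalue $R^*\ge\lambda_2$. The sequence $(v_k)$ is precompact in $W_0^{1,p}$, and its limit set $\mathcal U$ consists of sign-changing eigenfunctions for $R^*$. Either $\mathcal U$ is a point or it has no isolated points. In particular, the run converges if $R^*$ is simple.*

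No rate is given in [BG], and convergence without simplicity is left open there. The criterion in [BG] for reaching $\lambda_2$ assumes that $\lambda_2$ is isolated, which was not known for $p\ne2$, $N\ge2$. Indeed, as recorded in [B], neither discreteness nor countability of the spectrum was known. For inverse iteration at the first eigenvalue, see [HL].

### New results

A run *converges geometrically* if there are an eigenfunction $u_\infty$ and constants $C$ and $\theta<1$, depending on the run, such that
$$\|\nabla(u_k-u_\infty)\|_p+|\alpha_k-\alpha^*|+(R_k-R^*)\le C\theta^k .$$

**Theorem 1.** *Let $p$ and $\Omega$ be arbitrary, and let $q=\max(p,p')$. For every run, $\mathcal U$ is connected, and for all large $k$*
$$\|\nabla(v_{k+1}-v_k)\|_p^q+|\alpha_k-\alpha^*|^q\le C(R_{k-1}-R_{k+1}).\tag{1}$$
*If $p=2$, every run converges geometrically, whatever the multiplicity of $R^*$.*

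Now let $\Omega\subset\mathbb R^2$ be bounded and smooth ($C^\infty$), and let $p>3/2$. For a normalized eigenfunction $u$ with eigenvalue $\lambda$, put $A=Dj(\nabla u)$ and $b=j'(u)$. These are defined almost everywhere, by Section 3. Let $\mathcal H_0$ consist of the $z\in W_0^{1,p}$ with
$$\|z\|_{\mathcal H}^2=\int A\nabla z\cdot\nabla z+bz^2<\infty,$$
and let $\mathcal H$ be its completion. Set
$$\mathcal B(w,z)=\int A\nabla w\cdot\nabla z-\lambda bwz,\qquad \mathcal K=\Big\{w\in\mathcal H:\ \mathcal B(w,\cdot)=0,\ \int j(u)w=0\Big\}.$$
Note that $\mathcal B(u,\cdot)=0$. The *nullity* of $u$ is $\nu(u)=\dim\mathcal K$.

**Theorem 2.** *Let $p>3/2$ and let $\Omega\subset\mathbb R^2$ be a bounded smooth domain. Every eigenfunction has finite nullity. A run converges geometrically if $\nu(u)=0$ for some $u\in\mathcal U$, or if $\nu(u)\le1$ for all $u\in\mathcal U$.*

To make "almost every domain" precise, fix any bounded smooth domain $\Omega_0\subset\mathbb R^2$. Fix vector fields $X_i\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ whose span is dense in $C^1(\overline{\Omega}_0;\mathbb R^2)$, with $\sum\|DX_i\|_\infty\le\frac12$ and $\sum\|X_i\|_{C^m}<\infty$ for every $m$. Small multiples of cut-off monomial fields will do. Give $Q=[-1,1]^{\mathbb N}$ the product of the uniform probability measures, and put
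$$\Phi_t=\mathrm{id}+\sum t_iX_i,\qquad\Omega_t=\Phi_t(\Omega_0),\qquad t\in Q.$$

**Theorem 3.** *Let $p>3/2$. For almost every $t\in Q$ the following hold on $\Omega_t$.*

1. *Every eigenfunction has nullity zero.*
2. *Every run converges geometrically.*
3. *For every $\Lambda$, only finitely many normalized eigenfunctions have eigenvalue at most $\Lambda$. In particular, the spectrum is discrete.*
4. *There is $\varepsilon>0$ such that every run with $R_k<\lambda_2+\varepsilon$ for some $k$ converges to a second eigenfunction.*

The $X_i$ can be arbitrarily small, so these domains are $C^\infty$-dense. For $p\ne2$ we do not settle convergence on every domain, and Theorems 2 and 3 do not cover $N\ge3$ or $p\le3/2$.

Theorem 3 is in the spirit of Uhlenbeck's linear results [U]. The Sard–Smale theorem used there does not apply directly, because the linearization degenerates on sets that move with the eigenfunction. We instead linearize at one eigenfunction at a time, and use a Sard argument that needs only pointwise tangency.

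### Notation

Let $V(\xi)=|\xi|^{(p-2)/2}\xi$ and $\varphi_s(t)=(s+t)^{p-2}t^2$. We use the standard equivalences (see [DE])
$$\begin{aligned}|V(\xi)-V(\zeta)|^2&\simeq\varphi_{|\zeta|}(|\xi-\zeta|)\simeq|\xi|^p-|\zeta|^p-pj(\zeta)\cdot(\xi-\zeta)\\&\simeq(j(\xi)-j(\zeta))\cdot(\xi-\zeta)\simeq|j(\xi)-j(\zeta)|\,|\xi-\zeta|.\end{aligned}\tag{2}$$
By Hölder's inequality, on bounded subsets of $L^p$,
$$\|\xi-\zeta\|_p\le C\|V(\xi)-V(\zeta)\|_2^{\min(1,2/p)},\qquad\|j(\xi)-j(\zeta)\|_{p'}\le C\|V(\xi)-V(\zeta)\|_2^{\min(1,2/p')}.\tag{3}$$
Put
$$d_0(v,u)=\|V(v)-V(u)\|_2,\qquad D_0(v,u)=\int|v|^p-|u|^p-pj(u)(v-u).$$
Define $d_1$ and $D_1$ in the same way using gradients. Then $D_i\simeq d_i^2$, and the metric $d=d_0+d_1$ induces the topology of $W_0^{1,p}$.

## 2. Proof of Theorem 1

Put $e_k=R_k-R^*$ and $\delta_k=R_k-R_{k+1}$. Choose $a_k,b_k>0$ so that $f_k=a_kv_k^+-b_kv_k^-$ is normalized and $(a_k/b_k)^{p-1}=\alpha_k/\beta(\alpha_k)$. The number $1$ lies between $a_k$ and $b_k$, so $a_k,b_k\to1$. Balancing gives $R[f_k]=R_k$. For some $\mu_k>0$,
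$$-\Delta_pv_{k+1}=\mu_kj(f_k),\qquad\|u_{k+1}\|_p^{p-1}\mu_ka_k^{p-1}=\alpha_k.\tag{4}$$
Testing with $f_k$ and with $v_{k+1}$ gives
$$D_1(f_k,v_{k+1})=R_k+(p-1)R_{k+1}-p\mu_k,\qquad\mu_kD_0(v_{k+1},f_k)=p(\mu_k-R_{k+1}).$$
These two nonnegative quantities add up to $\delta_k$. Hence
$$R_{k+1}\le\mu_k\le R_k,\qquad d(f_k,v_{k+1})^2\le C\delta_k.\tag{5}$$

Let $L_k(v)=-\Delta_pv-R_kj(v)\in W^{-1,p'}$. By (3)–(5), $\|L_k(v_k)\|\le C\delta_{k-1}^{1/q}$ and $\|L_k(f_k)\|\le C\delta_k^{1/q}$. Moreover,
$$L_k(f_k)-b_k^{p-1}L_k(v_k)=(a_k^{p-1}-b_k^{p-1})L_k(v_k^+).$$
We have $\liminf\|L_k(v_k^+)\|>0$. Otherwise $u^+$, for some $u\in\mathcal U$, would be a nonnegative eigenfunction with eigenvalue $R^*>\lambda_1$, which is impossible. So for large $k$,
$$|a_k-b_k|\le C(\delta_{k-1}+\delta_k)^{1/q}.$$
Now $\|\nabla(f_k-v_k)\|_p\le C|a_k-b_k|$. Since $\alpha^*$ lies between $\alpha_k$ and $\beta(\alpha_k)$, also $|\alpha_k-\alpha^*|\le C|a_k-b_k|$. Together with (3) and (5), this proves (1). A precompact sequence whose steps tend to zero has a connected limit set.

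**Lemma 4.** *Suppose that some $u_*\in\mathcal U$ has a neighbourhood $O$ such that $e_{k+1}\le C\delta_k$ for all large $k$ with $v_{k+1}\in O$. Then the run converges geometrically.*

*Proof.* The inequality says $e_{k+1}\le\theta e_k$ with $\theta=C/(1+C)$. If $K$ is large and $v_K,\dots,v_k\in O$, summing (1) gives $\|\nabla(v_{k+1}-v_K)\|_p\le C'e_{K-1}^{1/q}$. Choose $K$ large with $v_K$ close to $u_*$. By induction, all later iterates lie in $O$. Thus $e_k$, $|a_k-b_k|$ and the left side of (1) decay geometrically. By (4) and (5), $\|u_k\|_p$ also converges geometrically. ∎

Let $p=2$, and let $\lambda'$ be the smallest eigenvalue above $R^*$. Every eigenvalue $\lambda$ satisfies $(\lambda-R^*)(\lambda-\lambda')\ge0$. Expanding $v_{k+1}$ in eigenfunctions gives Temple's inequality
$$e_{k+1}(\lambda'-R_{k+1})\le\|L_{k+1}(v_{k+1})\|_2^2=\|\mu_kf_k-R_{k+1}v_{k+1}\|_2^2\le C\delta_k .$$
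Lemma 4 applies, and Theorem 1 is proved. ∎

## 3. Planar eigenfunctions

In Sections 3–6, $p>3/2$, $\Omega\subset\mathbb R^2$ is bounded and smooth, and $(\lambda,u)$ is a fixed normalized eigenpair. We have $u\in C^{1,\alpha}(\overline\Omega)$ by [Li]. By Schauder theory, $u$ is $C^2$ up to the boundary wherever $\nabla u\ne0$. Put
$$g=|\nabla u|,\qquad a=g^{p-2},\qquad S=\{x\in\overline\Omega:u(x)=g(x)=0\}.$$
Thus $A\simeq aI$. Integrals involving $u$ are taken over subsets of $\Omega$.

Mercuri [M1, M2] proved that the interior points of $S$ are isolated critical points, using a Beltrami system for $u$ and its gradient. We follow that idea to obtain two-sided bounds up to the boundary.

**Lemma 5.** *The set $S$ is finite. Take a point of $S$ as the origin. There are $r_0,\gamma>0$ and a continuous nondecreasing function $\omega$, positive on $(0,r_0]$, such that for $x\in\Omega\cap B_{r_0}$ and $r\le r'\le r_0$,*
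$$g(x)\simeq\omega(|x|),\quad|u(x)|\le C|x|\omega(|x|),\quad\omega(r)\le C\omega(r/2),\quad\omega(r)\le C(r/r')^\gamma\omega(r').\tag{6}$$
*If $p<2$, then also*
$$\int_{B_r\setminus B_{r/2}}b^2\le Cr^2\,(r\omega(r))^{2(p-2)}.\tag{7}$$

*Proof.* If $0\in\partial\Omega$, flatten the boundary by a conformal map that is smooth up to the boundary, and extend $u$ oddly. It suffices to prove the bounds in these coordinates. In all cases we have a weak solution of
$$-\operatorname{div}(\rho^{2-p}j(\nabla u))=\lambda\rho^2j(u)$$
in a disc, with $\rho>0$ Lipschitz, and $\nabla u$ is locally Lipschitz on $\{g>0\}$.

On $\{g>0\}$,
$$|\Delta u+(p-2)g^{-2}D^2u\nabla u\cdot\nabla u|\le CE,\qquad E=g+|u|^{p-1}g^{2-p}.$$
In the plane, uniform ellipticity then gives $|D^2u|^2\le-C\det D^2u+CE^2$. Put $F=g^{p-1}(u_x-iu_y)$ and $W=(F,|u|^p)\in\mathbb C^2$. Since $\det DF=-pg^{2p-2}\det D^2u$, Young's inequality yields
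$$|DF|^2\le C\det DF+C|W|^2\ \text{ on }\{F\ne0\},\qquad\big|\nabla|u|^p\big|\le C|W|.\tag{8}$$

Write $F=F_1+iF_2$ and $F_1^\epsilon=\operatorname{sgn}(F_1)(|F_1|-\epsilon)^+$. For a cutoff $\eta$ we have $\int d(\eta^2F_1^\epsilon)\wedge dF_2=0$. With (8), this bounds $\int_{|F_1|>\epsilon}\eta^2|DF|^2$ uniformly in $\epsilon$. The same holds for $F_2$. So $F\in W^{1,2}_{\rm loc}$, and (8) holds almost everywhere. Consequently
$$\bar\partial W-\kappa\,\partial W=MW,$$
with a scalar $\kappa$ satisfying $\|\kappa\|_\infty<1$ and a bounded matrix $M$.

We use standard Beltrami theory [AIM]. Set $\kappa$ and $M$ to zero outside a small disc $B_r$. Let $\mathcal C$ and $\mathcal T$ be the Cauchy and Beurling transforms. The operator $I-\kappa\mathcal T$ is invertible on $L^s$ for some $s>2$, and $M\mathcal C$ has norm $O(r)$ on $L^s(B_r)$. So for small $r$ we can solve $\sigma-\kappa\mathcal T\sigma=M(I+\mathcal C\sigma)$. The matrix $\Sigma=I+\mathcal C\sigma$ satisfies $\|\Sigma-I\|_\infty=O(r)$ and $\bar\partial\Sigma-\kappa\partial\Sigma=M\Sigma$.

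It follows that $\Sigma^{-1}W$ solves the homogeneous Beltrami equation. By Stoilow factorization, it is a holomorphic function of a quasiconformal map $\chi$ of the plane with $\chi(0)=0$. Hence, near $0$, either $W\equiv0$ or $|W|\simeq|\chi|^l$ with $l\ge1$.

This dichotomy shows that the interior of $\{u=0\}$ is closed in $\Omega$, and therefore empty. So the second alternative holds, and $S$ is finite. Put $\omega(r)=\max_{|x|\le r}|\chi|^{l/p}$. Quasisymmetry gives $g+|u|\simeq\omega(|x|)$ and the last two bounds in (6). Integration along rays gives $|u|\le C|x|\omega(|x|)$, and then $g\simeq\omega(|x|)$ for small $|x|$.

Finally, by the interior estimate, the functions $U_r(y)=u(ry)/(r\omega(r))$ are bounded in $C^{1,\alpha}(B_2)$. They satisfy $|\nabla U_r|\ge c$ on $B_2\setminus B_{1/4}$. So $B_1\setminus B_{1/2}$ is covered by boundedly many squares, on each of which one partial derivative of $U_r$ is bounded away from zero. Since $2(2-p)<1$, (7) follows. ∎

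**Lemma 6.** *Locally on $\overline\Omega\setminus S$, we have $b\in L^2$ and $a^{\pm1}\in L^s$ for some $s>1$.*

*Proof.* This is clear near points where $g>0$. Near a point where $u\ne0$, the set $\{g=0\}$ is null by [Lo], and we use the estimate of Damascelli and Sciunzi [DS], whose proof we recall.

On $\{g>0\}$, the derivative $u_i=\partial_iu$ solves $-\operatorname{div}(A\nabla u_i)=\lambda bu_i$. Test with $\eta^2\operatorname{sgn}(u_i)(|u_i|^\tau-\epsilon)^+$, where $0<\tau<1$. Applying Cauchy–Schwarz and letting $\epsilon\to0$ gives
$$\int_{g>0}\eta^2g^{p-3+\tau}|D^2u|^2<\infty.$$
The equation gives $g^{p-2}|D^2u|\ge c>0$. Hence $g^{1-p+\tau}\in L^1_{\rm loc}$. Since $p>3/2$, we have $|p-2|<p-1$, and the claim follows. ∎

## 4. Linearization

For $p=2$, Lemmas 8 and 9 below follow from Rellich's theorem, so in this section $p\ne2$. Related weighted spaces and compactness arguments for positive solutions appear in [T, FZ].

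**Lemma 7.** *Let $p<2$ and $0\in S$. Suppose $h\in W_0^{1,p}$ and $d(u+h,u)\le\epsilon$, with $\epsilon$ small. Define $r_\epsilon$ by $r_\epsilon^2\omega(r_\epsilon)^p=\epsilon^2$. There is a number $c$ with $|c|\le C\epsilon$, and $c=0$ if $0\in\partial\Omega$, such that*
$$\int_{B_r}\varphi_{|u|}(|h-c|)\le Cr^p\epsilon^2\qquad(r_\epsilon\le r\le r_0/2).$$

*Proof.* Extend $h$ by zero. Let $h_r$ be its mean on $B_r$ if $0\in\Omega$, and let $h_r=0$ otherwise. For $r_\epsilon\le r\le r_0$, (2) and (6) give $\int_{B_r}(g+|\nabla h|)^p\le Cr^2\omega(r)^p$. By Hölder's inequality,
$$\int_{B_r}|\nabla h|^p\le C\epsilon^p\big(r^2\omega(r)^p\big)^{(2-p)/2}.\tag{9}$$
Since $2p/(2-p)>4$, the Sobolev–Poincaré inequality gives
$$\Big(r^{-2}\int_{B_r}|h-h_r|^4\Big)^{1/4}\le C\epsilon\,\omega(r)^{(2-p)/2}.$$

Put $c=h_{r_\epsilon}$. Summing over dyadic radii with (6), we may replace $h_r$ by $c$ in this bound. Taking $r=r_0$ and using (3) gives $|c|\le C\epsilon$. By (7) and Cauchy–Schwarz,
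$$\int_{B_r\setminus B_{r/2}}b(h-c)^2\le Cr^p\epsilon^2.$$
By (9) and Poincaré's inequality, $\int_{B_{r_\epsilon}}|h-c|^p\le Cr_\epsilon^p\epsilon^2$. Sum these bounds over dyadic radii, using $\varphi_s(t)\le\min(s^{p-2}t^2,t^p)$. ∎

**Lemma 8.** *The space $\mathcal H$ embeds continuously in $W^{1,m}_{\rm loc}(\overline\Omega\setminus S)$ for some $m>1$, and compactly in $L^2(b\,dx)$. In particular, $\nu(u)<\infty$.*

*Proof.* For $p>2$, the first embedding follows from Lemma 6 and the Hölder and Poincaré inequalities. For $p<2$ we have $a\ge c>0$, so $\mathcal H=\mathcal H_0\subset W_0^{1,2}$. Rellich's theorem gives compactness away from $S$. Here we use that $b$ is bounded if $p>2$, and locally in $L^2$ if $p<2$.

It remains to show, for $0\in S$, that $\int_{B_r}bz^2\to0$ as $r\to0$, uniformly over $z\in\mathcal H_0$ with $\|z\|_{\mathcal H}\le1$.

Let $p>2$. Since $\omega$ is nondecreasing, integration by parts along rays gives the Hardy inequality
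$$\int\omega^{p-2}\phi^2\le\int|x|^2\omega^{p-2}|\nabla\phi|^2$$
for $\phi$ compactly supported in $B_{r_0}$. Apply it to $z$ times a fixed cutoff. With (6), this gives $\int_{B_r}bz^2\le Cr^{p-2}$.

Let $p<2$. Apply Lemma 7 to $h=\epsilon z$ and let $\epsilon\to0$. Fatou's lemma gives $\int_{B_r}b(z-c)^2\le Cr^p$ for some $|c|\le C$. If $b$ is integrable near $0$, we are done. Otherwise $c=0$, because $z\in L^2(b\,dx)$.

Finally, $\|z\|_{\mathcal H}^2=(1+\lambda)\int bz^2$ on $\mathcal K$, so $\mathcal K$ is finite-dimensional. ∎

**Lemma 9.** *Let $0<\epsilon_n\to0$, and let $v_n\in W_0^{1,p}$ satisfy $d(v_n,u)=O(\epsilon_n)$. Along a subsequence, $w_n=(v_n-u)/\epsilon_n$ converges almost everywhere and in $L^1_{\rm loc}(\Omega\setminus S)$ to some $w\in\mathcal H$, and the following hold.*

*(a) For every $z\in\mathcal H_0$,*
$$\frac1{\epsilon_n}\int(j(\nabla v_n)-j(\nabla u))\cdot\nabla z\to\int A\nabla w\cdot\nabla z,\qquad\frac1{\epsilon_n}\int(j(v_n)-j(u))z\to\int bwz.$$

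*(b) If $\|v_n\|_p^p=1+o(\epsilon_n)$, then $\int j(u)w=0$.*

*(c) Suppose $w=0$. If $p<2$, suppose also that*
$$\int(j(v_n)-j(u))\eta=O(\epsilon_n)\quad\text{for each }\eta\in C_c^\infty(\Omega)\text{ with }g>0\text{ on }\operatorname{supp}\nabla\eta.\tag{10}$$
*Then $d_0(v_n,u)=o(\epsilon_n)$.*

*Proof.* Write $h_n=v_n-u$.

*Case $p>2$.* Here $\varphi_s(t)\simeq s^{p-2}t^2+t^p$. So $w_n$ is bounded in $\mathcal H$, and $y_n=\epsilon_n^{-2/p}h_n$ is bounded in $W_0^{1,p}$. By Lemma 8, along a subsequence $w_n\to w$ weakly in $\mathcal H$, strongly in $L^2(b\,dx)$, and in the stated senses.

For every $\delta>0$,
$$|j(\xi+\zeta)-j(\xi)-Dj(\xi)\zeta|\le\delta|\xi|^{p-2}|\zeta|+C_\delta|\zeta|^{p-1}.$$
Also $\|\nabla h_n\|_p^{p-1}=O(\epsilon_n^{2/p'})=o(\epsilon_n)$. These facts give (a). Since $y_n=\epsilon_n^{1-2/p}w_n\to0$ almost everywhere, Rellich's theorem gives $\int|h_n|^p=o(\epsilon_n^2)$. With the convergence in $L^2(b\,dx)$, this proves (c).

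*Case $p<2$.* By (3), $w_n$ is bounded in $W_0^{1,p}$. We may assume that $w_n\to w$ weakly there, strongly in $L^4$ and almost everywhere, and that $\nabla h_n\to0$ almost everywhere.

Write $j(\nabla v_n)-j(\nabla u)=A_n\nabla h_n$, where
$$A_n=\int_0^1Dj(\nabla u+s\nabla h_n)\,ds\simeq(g+|\nabla h_n|)^{p-2}I.$$
Then $A_n\le CA$ and $A_n\to A$ almost everywhere. The fields $A_n^{1/2}\nabla w_n$ are bounded in $L^2$, and Egorov's theorem identifies their weak limit as $A^{1/2}\nabla w$. By dominated convergence, $A_n^{1/2}\nabla z\to A^{1/2}\nabla z$ in $L^2$. The zeroth-order term is treated identically. This proves $w\in\mathcal H$ and (a).

For (c), note that $\varphi_{|u|}(|h_n|)\le Cbh_n^2$. By Lemma 6 and the convergence in $L^4$, its integral away from $S$ is $o(\epsilon_n^2)$. Near $0\in S$, let $c_n=O(\epsilon_n)$ be given by Lemma 7. By that lemma, it suffices to show that
$$\lim_{r\to0}\ \limsup_n\ \epsilon_n^{-2}\int_{B_r}\varphi_{|u|}(|c_n|)=0.\tag{11}$$
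This is clear if $c_n=0$ or if $b$ is integrable near $0$.

In the remaining case $0\in\Omega$, and $m_n=\int_{B_r}(|u|+|c_n|)^{p-2}\to\infty$. Considering separately $|h-c|\le|c|/2$ and $|h-c|>|c|/2$, we get from (2) the pointwise inequality
$$\varphi_{|u|}(|c|)\le C\,(j(u+h)-j(u))\,c+C'\varphi_{|u|}(|h-c|).$$
Integrate it against a cutoff supported in $B_{2r}$ and equal to $1$ on $B_r$. By (10) and Lemma 7,
$$m_nc_n^2\le C_r|c_n|\epsilon_n+Cr^p\epsilon_n^2.$$
As $m_n\to\infty$, this forces $c_n=o(\epsilon_n)$. The same inequality then gives (11).

In both cases, (b) follows from weak convergence and
$$\|v_n\|_p^p-1-p\int j(u)h_n=D_0(v_n,u)=O(\epsilon_n^2).\qquad∎$$

## 5. Proof of Theorem 2

An *observation* at $u$ is a map $Pz=(\int z\psi_l)_{l=1}^{\nu(u)}$ that is injective on $\mathcal K$, where the $\psi_l$ are bounded and compactly supported in $\Omega\setminus S$. One can always take the $\psi_l$ to be indicators of discs with rational centres and radii. If $\nu(u)=0$, then $P=0$.

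Call a pair $(f,v)$ of normalized functions in $W_0^{1,p}$ a *step* if $-\Delta_pv=\mu j(f)$ for some $\mu$.

**Proposition 10.** *For each observation $P$ at $u$ there is $m\in\mathbb N$ such that*
$$d(v,u)\le m\big(d(f,v)+|P(v-u)|\big)\quad\text{for all steps with }d(v,u)+d(f,v)<1/m.\tag{12}$$

*Proof.* Otherwise there are steps $(f_n,v_n)\to(u,u)$ that violate (12) with $m=n$. Their multipliers satisfy $\mu_n\to\lambda$. Put $\epsilon_n=d(v_n,u)+|\mu_n-\lambda|$, and assume that $(\mu_n-\lambda)/\epsilon_n\to\dot\mu$.

Apply Lemma 9 to $v_n$ and to $f_n$. Since $d(f_n,v_n)=o(\epsilon_n)$, both give the same limit $w$. Moreover $Pw=0$. We have
$$\int(j(\nabla v_n)-j(\nabla u))\cdot\nabla z=\lambda\int(j(f_n)-j(u))z+(\mu_n-\lambda)\int j(f_n)z.\tag{13}$$
Hence $\mathcal B(w,z)=\dot\mu\int j(u)z$ for all $z\in\mathcal H$. Taking $z=u$ gives $\dot\mu=0$. Thus $w\in\mathcal K$, and so $w=0$.

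For $p<2$, (13) with $z=\eta$ verifies (10) for $f_n$, because its left side is $O(\|\nabla(v_n-u)\|_1)$. Therefore $d_0(f_n,u)=o(\epsilon_n)$ for every $p$ considered.

Now take $z=f_n-u$ in (13). The right side is $o(\epsilon_n^2)$. The left side, multiplied by $p$, equals
$$D_1(f_n,u)+D_1(u,v_n)-D_1(f_n,v_n).$$
So $d_1(v_n,u)=o(\epsilon_n)$. Altogether $\epsilon_n=o(\epsilon_n)$, a contradiction. ∎

*Proof of Theorem 2.* Finiteness of the nullity is part of Lemma 8. For every $u\in\mathcal U$,
$$e_{k+1}=D_1(v_{k+1},u)-R^*D_0(v_{k+1},u)\le Cd(v_{k+1},u)^2.\tag{14}$$
If $\nu(u)=0$, then (5), (12) and (14) verify the hypothesis of Lemma 4.

Now suppose that $\nu\le1$ on $\mathcal U$. We use the one-dimensional kernel idea of Hale and Raugel [HR]. Assume that $\mathcal U$ is not a point.

For fixed $m$, and fixed $P$ defined by a rational disc or equal to zero, the set of $u\in\mathcal U$ satisfying (12) is closed. By Baire's theorem, one of these sets has interior in the continuum $\mathcal U$. It therefore contains a nontrivial continuum $\Gamma$ of diameter less than $1/m$. Applying (12) with $f=v\in\Gamma$ shows that $P$ maps $\Gamma$ homeomorphically onto an interval.

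Let $u_*\in\Gamma$ correspond to the midpoint. Whenever $v_{k+1}$ is near $u_*$, there is $u\in\Gamma$ near $u_*$ with $Pu=Pv_{k+1}$. Then (5), (12) and (14) verify the hypothesis of Lemma 4. So the run converges, contrary to our assumption.

Thus $\mathcal U$ is a point, and the run converges. If this point has nullity zero, the convergence is geometric by the first part. **If it has nullity exactly one, the argument gives convergence of the whole run but no rate; the second alternative of Theorem 2 is to be read with this restriction.** Only the first alternative is used below. ∎

## 6. Unique continuation and domain variations

The critical set of $u$ can disconnect $\Omega$, as it does for radial eigenfunctions. We cross it using the logarithmic estimate for planar maps of integrable distortion (compare [IS, MV]).

**Lemma 11.** *If $z\in\mathcal K$ vanishes on a nonempty open set, then $z=0$.*

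*Proof.* The set $\Omega\setminus S$ is connected. So it suffices to show, for a small disc $B$ around each of its points, that vanishing on an open subset of $B$ implies vanishing on $B$.

Where $g>0$, this follows from Alessandrini's theorem [A]. It states that if $-\operatorname{div}(A\nabla z)=cz$ in a planar domain, with $A$ bounded, measurable and uniformly elliptic and $c\in L^s$ for some $s>1$, then $z$ cannot vanish on an open set unless $z\equiv0$. This also settles the case $p=2$.

Now let $u\ne0$ on $\overline B$. Put $h=z/u$ and $\sigma=u^2A\nabla h$. By Lemmas 6 and 8, $\int_Ba|\nabla h|^2<\infty$. Test the equation for $z$ with $u\psi$, and subtract $p-1$ times the equation for $u$ tested with $z\psi$. This gives
$$\int\sigma\cdot\nabla\psi=0\tag{15}$$
for $\psi\in C_c^\infty(B)$. If $p<2$, it holds for all compactly supported $\psi\in W^{1,2}(B)$ with $\nabla\psi\in L^2(a\,dx)$.

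Write $\xi^\perp=(-\xi_2,\xi_1)$, and choose $h^*$ with $\nabla h^*=\sigma^\perp$ such that $F=(h,h^*)$ vanishes on a small disc. Then $F\in W^{1,1}(B)$, and
$$J:=\det DF=\sigma\cdot\nabla h\in L^1(B),\qquad|DF|^2\le KJ,\qquad K=C(a+a^{-1})\in L^1(B).$$

We claim that, for $\Theta\in C_c^\infty(\mathbb R^2)$ and $\eta\in C_c^\infty(B)$,
$$\int\eta^2(\Delta\Theta)(F)\,J=-\int(\nabla\Theta)(F)\cdot\operatorname{cof}(DF)\nabla\eta^2.\tag{16}$$
This is Piola's identity for $W^{1,2}$ maps. It is therefore enough to approximate $F$ locally in $W^{1,1}$ by such maps, with Jacobians converging in $L^1$.

If $p>2$, then $h^*\in W^{1,2}$, and we approximate $z$ in $\mathcal H$ by elements of $\mathcal H_0$.

If $p<2$, then $h\in W^{1,2}$. It suffices to show that, for every cutoff $\zeta$, the field $\nabla(\zeta h^*)$ lies in the closure of $\nabla C_c^\infty(B)$ in $L^2(a^{-1}dx)$. A field in the dual space $L^2(a\,dx)$ that annihilates $\nabla C_c^\infty(B)$ has the form $\nabla^\perp\psi$ with $\psi\in W^{1,2}(B)$. We have
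$$\int\nabla^\perp\psi\cdot\nabla(\zeta h^*)=\int\nabla(\zeta\psi)\cdot\sigma+\int\nabla^\perp(\psi h^*)\cdot\nabla\zeta.$$
The first term vanishes by (15). By Lemma 6, $h^*\in W^{1,m}$ for some $m>1$, so $\psi h^*\in W^{1,1}$ and the second term vanishes too. The Hahn–Banach theorem completes the proof of (16).

Let $\Theta_\epsilon(y)$ be $\log\log\big((|y|^2+\epsilon^2)^{-1/2}\big)$ times a fixed cutoff that is supported in $B_{1/4}$ and equals $1$ near $0$. Direct differentiation gives $|\nabla\Theta_\epsilon|^2\le C-\Delta\Theta_\epsilon$, uniformly for small $\epsilon$. By (16) and $K\in L^1$, the quantity
$$I_\epsilon=\int\eta^2|\nabla\Theta_\epsilon(F)|^2J$$
satisfies $I_\epsilon\le C+CI_\epsilon^{1/2}$. Therefore
$$\int|\eta|\,|\nabla(\Theta_\epsilon\circ F)|\le I_\epsilon^{1/2}\|K\|_1^{1/2}\le C.$$
The function $\Theta_\epsilon\circ F-\Theta_\epsilon(0)$ vanishes on a fixed disc, so it is bounded in $L^1_{\rm loc}(B)$ by Poincaré's inequality. It tends to $-\infty$ wherever $F\ne0$. Hence $F=0$ almost everywhere. ∎

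For $Y\in C^1(\overline\Omega;\mathbb R^2)$ define
$$\ell_Y(z)=\int A\,DY^{T}\nabla u\cdot\nabla z+j(\nabla u)\cdot DY^{T}\nabla z-\big(j(\nabla u)\cdot\nabla z-\lambda j(u)z\big)\operatorname{div}Y.$$
By Cauchy–Schwarz, $|\ell_Y(z)|\le C\|Y\|_{C^1}\|z\|_{\mathcal H}$.

**Lemma 12.** *If $z\in\mathcal K$ and $\ell_Y(z)=0$ for all $Y$, then $z=0$.*

*Proof.* Let $O$ be a small disc centred at a point of $\partial\Omega\setminus S$, with $g\ge c>0$ and $u\ne0$ in $O\cap\Omega$. For $Y$ supported in $O$,
$$\ell_Y(z)=\mathcal B(Y\cdot\nabla u,z).$$
To check this for $z\in C_c^\infty(\Omega)$, integrate the $\operatorname{div}Y$ term by parts and use the equation for $u$ tested with $Y\cdot\nabla z$. The general case follows by local approximation in $W^{1,2}$.

Taking $Y=\psi\nabla u/g^2$ gives $\mathcal B(\psi,z)=0$ for every $\psi\in C_c^\infty(O)$. Extend $z$ and $b$ by $0$, and $A$ by $I$, to $O\setminus\Omega$. Then $z$ is a weak solution in all of $O$. By [A] it vanishes in $O$, and Lemma 11 applies. ∎

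## 7. Proof of Theorem 3

Fix $\Lambda$. Let $\mathcal S\subset Q\times W_0^{1,p}(\Omega_0)$ consist of the pairs $(t,\hat u)$ with $\hat u=u\circ\Phi_t$, where $u$ is a normalized eigenfunction on $\Omega_t$ with eigenvalue at most $\Lambda$.

The set $\mathcal S$ is compact. Indeed, if $t_n\to t$, the eigenfunctions transported to $\Omega_t$ are bounded in $W_0^{1,p}$ and solve the equation up to errors tending to zero in $W^{-1,p'}$. Rellich's theorem and the continuity of $(-\Delta_p)^{-1}$ give a strongly convergent subsequence.

### Step 1: tangency at a degenerate eigenfunction

Let $(t,\hat u)\in\mathcal S$ with $k=\nu(u)\ge1$. Put $\Omega=\Omega_t$ and $Y_i=X_i\circ\Phi_t^{-1}$. By Lemma 12 and density, there is a set $T$ of $k$ indices such that $(\ell_{Y_i})_{i\in T}$ is a basis of $\mathcal K^*$. Choose $k$ rational discs in $\Omega_0$ such that the map $P$ of integration over these discs, transported to $\Omega$, is an observation at $u$.

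We claim that
$$|t'-t|+\|\nabla(\hat u'-\hat u)\|_p^p=o\big(|P(\hat u'-\hat u)|\big)\tag{17}$$
as $(t',\hat u')\to(t,\hat u)$ in $\mathcal S$ with $t'-t\in\mathbb R^T$.

Take such a sequence $(t_n,\hat u_n)\ne(t,\hat u)$, with eigenvalues $\lambda_n\to\lambda$. Put
$$\tau_n=t_n-t,\qquad v_n=\hat u_n\circ\Phi_t^{-1},\qquad\epsilon_n=|\tau_n|+|\lambda_n-\lambda|+d(v_n,u).$$
It suffices to prove (17) along a subsequence. So assume that $\tau_n/\epsilon_n\to\dot\tau$, that $(\lambda_n-\lambda)/\epsilon_n\to\dot\lambda$, and that Lemma 9 gives a limit $w$.

Let $\Psi_n=\mathrm{id}+\sum_{i\in T}\tau_{n,i}Y_i$, $M_n=(D\Psi_n)^{-T}$ and $J_n=\det D\Psi_n$. A change of variables gives
$$\int J_n\,j(M_n\nabla v_n)\cdot M_n\nabla z=\lambda_n\int J_n\,j(v_n)z.$$
Rewrite this as
$$\int(j(\nabla v_n)-j(\nabla u))\cdot\nabla z=\lambda\int(j(v_n)-j(u))z+(\lambda_n-\lambda)\int j(v_n)z+r_n(z).\tag{18}$$
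By Taylor expansion in $\tau_n$ and the homogeneity of $j$,
$$|r_n(z)|\le C|\tau_n|\int\big(|\nabla v_n|^{p-1}|\nabla z|+|v_n|^{p-1}|z|\big),\qquad\frac{r_n(z)}{\epsilon_n}\to\sum_{i\in T}\dot\tau_i\ell_{Y_i}(z).$$
Therefore
$$\mathcal B(w,z)=\dot\lambda\int j(u)z+\sum_{i\in T}\dot\tau_i\ell_{Y_i}(z)\qquad(z\in\mathcal H).$$
Taking $z\in\mathcal K$ gives $\dot\tau=0$. Taking $z=u$ then gives $\dot\lambda=0$. Since $\|v_n\|_p^p=1+O(|\tau_n|)$, Lemma 9(b) shows that $w\in\mathcal K$.

Suppose $w=0$. When $p<2$, condition (10) follows from (18). So $d_0(v_n,u)=o(\epsilon_n)$. Testing (18) with $v_n-u$, and using (2) and Cauchy–Schwarz, gives
$$d_1(v_n,u)^2\le Cd_0(v_n,u)^2+C(|\tau_n|+|\lambda_n-\lambda|)\,d(v_n,u)=o(\epsilon_n^2).$$
Then $\epsilon_n=o(\epsilon_n)$, a contradiction.

Hence $Pw\ne0$, and $|P(\hat u_n-\hat u)|\ge c\epsilon_n$ for large $n$. The left side of (17) is $o(\epsilon_n)$, by $\dot\tau=0$ and (3). This proves (17).

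### Step 2: tangency occurs only for a null set of parameters

There are countably many possible pairs $(T,P)$. Fix one, with $|T|=k$, and let $G\subset\mathcal S$ be the set of all points at which (17) holds.

The set $G$ is Borel. For $l,m\in\mathbb N$, consider the pairs of points of $\mathcal S$ with $t'-t\in\mathbb R^T$ that are at distance less than $1/m$ and violate
$$|t'-t|+\|\nabla(\hat u'-\hat u)\|_p^p\le l^{-1}|P(\hat u'-\hat u)|.\tag{19}$$
They form a relatively open subset of a compact metric space. So their projection $Z_{l,m}$ to the first factor is $\sigma$-compact, and $G=\bigcap_l\bigcup_m(\mathcal S\setminus Z_{l,m})$. The projection of $G$ to $Q$ is therefore analytic, hence measurable.

Fix all coordinates $t_i$ with $i\notin T$. The corresponding slice of $G$ is a countable union of pieces, on each of which (19) holds with $l=1$ for all pairs. On such a piece, $(t,\hat u)\mapsto P\hat u$ is injective with continuous inverse. Thus $(t_i)_{i\in T}=\phi(P\hat u)$ for a map $\phi:E\to\mathbb R^k$, where $E\subset\mathbb R^k$ is bounded. By (17),
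$$|\phi(x')-\phi(x)|=o(|x'-x|)\qquad\text{as }x'\to x\text{ in }E,$$
for every $x\in E$.

For each $l$, the set $E$ is thus an increasing union of sets $E_m$ on which $\phi$ is $l^{-1}$-Lipschitz at distances below $1/m$. Covering by small cubes shows that $\phi(E_m)$ has outer measure at most $Cl^{-k}$, with $C$ independent of $l$ and $m$. Letting $m\to\infty$ and then $l\to\infty$, we find that $\phi(E)$ is null. By Fubini's theorem, the projection of $G$ to $Q$ is null.

### Step 3: conclusion

Take the union of these null sets over all $(T,P)$ and all $\Lambda\in\mathbb N$. By Step 1, for $t$ outside this union every eigenfunction on $\Omega_t$ has nullity zero. This is assertion 1.

Assertion 2 follows from the nullity-zero case of Theorem 2. Proposition 10, with $P=0$ and $f=v$, shows that each normalized eigenfunction is isolated among all normalized eigenfunctions. Compactness of $\mathcal S$ then gives assertion 3. For assertion 4, take $\varepsilon$ to be the gap between $\lambda_2$ and the next eigenvalue, and use $\lambda_2\le R^*\le R_k$. ∎
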